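\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\zn}[1]{\langle #1\rangle}
\newcommand{\fn}[1]{[\![#1]\!]}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\bf Well-posedness of Fully Nonlinear Stochastic Systems and Fractional $p$-Laplace Equations Driven by Transport Noise of Arbitrary Size}
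\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study fully nonlinear stochastic systems of any order on the torus, with a noise that depends nonlinearly on derivatives of up to half that order. We show that a unique maximal solution exists as soon as the top Lyapunov exponent of the principal symbol, linearized at the initial datum, is negative. The solution is smooth at positive times and depends continuously on the datum. If the exponent is positive, there are arbitrarily close data for which almost surely no local solution of comparable regularity exists. No coercivity, monotonicity, smallness or growth condition is imposed. The obstacle is that the linearized equation controls only moments of a small order $\theta<1$. We overcome it by a maximal regularity estimate in a quasi-Banach space on which nonlinear maps lose no derivatives. As an application, we solve the fractional $p$-Laplace equation, for $p=2$ and $p\ge4$, with superlinear transport noise of any growth and intensity (nondegenerate if $p\ge 4$).
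\end{abstract}

\section{Introduction}

The subject of this paper is the Cauchy problem for nonlinear stochastic equations whose noise involves derivatives of the solution and is not dominated by the drift.

Let $\T^d=(\R/2\pi\mathbb Z)^d$ and let $W_k$, $k\ge1$, be independent Brownian motions. Two It\^o equations serve as models. The first is the system
\begin{equation}\label{sys}
du=f(x,u,\nabla u,\nabla^2u)\,dt+\sum_kg_k(x,u,\nabla u)\,dW_k,\qquad u(t,x)\in\R^N.
\end{equation}
The second is the fractional $p$-Laplace equation
\begin{equation}\label{lap}
du+(-\Delta)^s_pu\,dt=f(x,u)\,dt+\sum_kg_k\big(x,u,(-\Delta)^{s/2}u\big)\,dW_k,\qquad 0<s<1.
\end{equation}
The functions $f$ and $g_k$ are smooth and may grow at any rate.

The variational theory of such equations goes back to \cite{par,kry}. It was extended to locally monotone coefficients in \cite{liu} and to fully local monotone coefficients in \cite{roc}. Wang \cite{wan} developed it further and proved global well-posedness of fractional $p$-Laplace equations on bounded domains with polynomial drift and superlinear noise. In the applications of \cite{wan}, the noise contains derivatives only when $p=2$, and that part of the noise is globally Lipschitz with a constant bounded by the dissipation. Such a bound is built into the method. If $a(x,\xi)$ and $b_k(x,\xi)$ are the principal symbols of the linearized drift and noise, the energy inequality asks for the stochastic parabolicity condition
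\begin{equation}\label{coer}
2\operatorname{Re}(av,v)+\sum_k|b_kv|^2\le-c|v|^2,\qquad v\in\mathbb C^N,\ |\xi|=1,
\end{equation}
with $c>0$, or with $c=0$ for degenerate equations.

We determine what replaces \eqref{coer} when one asks only that the nonlinear equation be solvable. Let $\lambda(a,b)$ be the top Lyapunov exponent of the matrix equation
\begin{equation}\label{U}
dU=aU\,dt+\sum_kb_kU\,dW_k,\qquad U(0)=I,
\end{equation}
and let $\Lambda(u_0)$ be its supremum over $x\in\T^d$ and $|\xi|=1$, the symbols being taken at the datum $u_0$. For \eqref{sys} and $u_0\in H^\sigma$ with $\sigma>2+\frac d2$, we prove the following.
\begin{quote}\it
If $\Lambda(u_0)<0$, there is a unique maximal solution, smooth for $t>0$, and it exists until it blows up or reaches the set $\{\Lambda\ge0\}$. If $\Lambda(u_0)>0$, there are data arbitrarily close to $u_0$ in $H^\sigma$ that almost surely admit no local solution, even if a small loss of derivatives is allowed.
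\end{quote}
The same holds for nonlocal systems of any order $m>0$, and the existence part covers all data in $C^\alpha$, $\alpha>m$. The relation to earlier work is as follows.

(i). The known general conditions are moment conditions. Lototsky and Zhong \cite{lot} gave a mean-square Petrovskii condition for linear systems with constant coefficients. Linear systems with variable coefficients are treated in \cite{kim,por,dul} under conditions that control moments of order at least two. The closest precursor of our result is due to Brze\'zniak and Veraar \cite{brv}. They solved
$$du=u_{xx}\,dt+(2\alpha\partial_x+2\beta|\partial_x|)u\,dW$$
explicitly and found the threshold $2\alpha^2+2\beta^2(\theta-1)=1$ for moments of order $\theta>1$. They also pointed out that $2\alpha^2-2\beta^2<1$ can be read as a parabolicity condition, and offered the example as a guide to a general theory. The last inequality is exactly $\Lambda<0$ for their equation.

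(ii). The local theory of quasilinear and fully nonlinear equations in \cite{hor,agv,agr} rests on stochastic maximal regularity with moments of order at least two. The viscosity theory \cite{lio} is restricted to scalar equations with a comparison principle. Neither is available here. By the classical link between sample and moment stability \cite{arn}, $\lambda<0$ gives decay of $\E\|U(t)\|^\theta$ only for small $\theta$. For $\theta<1$ Minkowski's inequality fails, so Duhamel's integral cannot be estimated. We cut each frequency $2^j$ into time intervals of length $2^{-mj}$ and sum the $\theta$-th powers of the suprema over these intervals. Duhamel's formula then becomes a sum, and a maximal regularity estimate follows (Lemma \ref{lin}).

(iii). In ordinary Sobolev norms the linear problem may lose up to $m/\theta$ derivatives at exceptional times. In our space the nonlinear terms lose none (Lemma \ref{non}). The proof uses the frequency splitting of nonlinear interpolation \cite{tar}. Since a quasi-norm need not be Lipschitz, we replace the usual truncation by an iteration on decreasing stochastic intervals. The proof of nonexistence adapts the high frequency method of the Lax--Mizohata theorem \cite{miz,met}.

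(iv). For $p>2$, equation \eqref{lap} is not locally monotone in $L^2$ even with the noise $\gamma(-\Delta)^{s/2}u\,dW$, however small $\gamma\ne0$ is: near $u=0$ the It\^o term is quadratic and the dissipation is of order $p$. We prove local well-posedness for $p=2$, and for $p\ge4$ with nondegenerate noise, for all data in $C^\alpha$, $\alpha>s$. For a dissipative drift of any growth and the linear noise above, the solution is global with a probability that tends to one as $|\gamma|\to\infty$.

Our results concern the torus and, apart from the last one, are local in time. They therefore do not contain the global results of \cite{wan} for $L^2$ data on bounded domains. The borderline case $\Lambda=0$ and the range $2<p<4$ in \eqref{lap} are not treated.

Section 2 proves well-posedness (Theorems \ref{main1} and \ref{main2}) and ill-posedness (Theorem \ref{main3}) for an abstract equation. Section 3 applies these results to fully nonlinear systems (Theorem \ref{full}) and to \eqref{lap} (Theorems \ref{pla} and \ref{glob}). Standard tools are collected in the Appendix.

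\section{Well-posedness of an abstract system}

\subsection{Assumptions and main results}

Fix $N\ge1$, $m>0$ and $2\le q<\infty$. The filtration $(\calf_t)$ satisfies the usual conditions. We write $|\cdot|_q$ for the norm of $L^q(\T^d)$, and $|g|_q^2=\sum_k|g_k|_q^2$ for a sequence $g=(g_k)$. Let $\chi$ be smooth and radial, with $\chi=1$ for $|\xi|\le\frac12$ and $\chi=0$ for $|\xi|\ge1$. Put $S_j=\chi(2^{-j}D)$ for $j\ge0$, $S_j=0$ for $j<0$, and $\Delta_j=S_j-S_{j-1}$. Thus $\Delta_0u$ is the mean of $u$. For an $\R^N$-valued distribution $u$, and for a pair $\bff=(f,g)$ of a drift and a noise coefficient, set
$$|u|_{(j)}=|\Delta_ju|_q,\qquad |\bff|_{(j)}=2^{-mj}|\Delta_jf|_q+2^{-mj/2}|\Delta_jg|_q,\qquad \|\cdot\|_\sigma^2=\sum_{j\ge0}4^{\sigma j}|\cdot|_{(j)}^2.$$
The corresponding spaces are $E^\sigma=B^\sigma_{q,2}$ and $Y^\sigma=E^{\sigma-m}\times\ell^2(E^{\sigma-m/2})$. For $q=2$, $E^\sigma=H^\sigma$. We abbreviate $f\,dt+\sum_kg_k\,dW_k$ to $\bff\,d\bW$ and consider
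\begin{equation}\label{sde}
du=\bF(u)\,d\bW,\qquad u(0)=u_0.
\end{equation}
The following assumptions involve numbers $\rho<M$ and $\kappa\in(0,1)$. In (H2) and (H3), $u$ and $w$ are trigonometric polynomials, $\|u\|_\rho\le R$, and $R>0$ is arbitrary.

\medskip
{\bf (H1)} (Differentiability) The map $\bF:E^\rho\to Y^\rho$ is Fr\'echet differentiable, and $D\bF$ is Lipschitz on bounded sets.

\medskip
{\bf (H2)} (Tame estimate) $\bF(0)\in Y^M$ and $\|D\bF(u)w\|_M\le C_R(\|w\|_M+\|u\|_M\|w\|_\rho)$.

\medskip
{\bf (H3)} (Principal part) $\|D\bF(u)w-\bL(u)w\|_\rho\le C_R\|w\|_{\rho-\kappa}$, where
\begin{equation}\label{L}
\bL(u)w=\Big(\sum_la_l(x,Ju)\varphi_l(D)w,\ \Big(\sum_lb_{kl}(x,Ju)\psi_l(D)w\Big)_k\Big).
\end{equation}
The sums over $l$ are finite, and $J$ is a Fourier multiplier that is bounded from $E^\rho$ to $C^\kappa(\T^d;\R^n)$. The scalar symbols $\varphi_l,\psi_l$ are smooth away from $0$, positively homogeneous of degrees $m$ and $m/2$, and preserve real functions. The real $N\times N$ matrices $a_l,b_{kl}$ are smooth, with $\sum_k\|b_{kl}\|^2_{C^i(K)}<\infty$ for all $i$ and all compact $K\subset\T^d\times\R^n$.

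\medskip
Note that (H2) gives $\|\bF(u)\|_M\le C_R(1+\|u\|_M)$. The symbol at $(u,x,\xi)$, for $u\in E^\rho$, is the pair $(a,b)$ with
$$a=\sum_la_l(x,Ju(x))\varphi_l(\xi),\qquad b_k=\sum_lb_{kl}(x,Ju(x))\psi_l(\xi).$$
With $U$ as in \eqref{U}, let
$$\lambda(a,b)=\lim_{t\to\infty}t^{-1}\E\log\|U(t)\|,\qquad\Lambda(u)=\sup_{x\in\T^d,\,|\xi|=1}\lambda(a,b).$$
For $0<\theta\le1$, let $\cals_\theta$ be the set of pairs $(a,b)$ such that $\E\|U(t)\|^\theta<1$ for some $t>0$. Let $\calp_\theta$ be the set of $u\in E^\rho$ whose symbols lie in $\cals_\theta$ for all $x$ and all $|\xi|=1$. By Brownian scaling they then do so for all $\xi\ne0$.

We call $(r,\theta)$ \emph{admissible} if $0<\theta\le1$ and $\rho<r<M-m/\theta$. Let $h_j=2^{-mj}$ and $I_{j,n}=[nh_j,(n+1)h_j)$. For nonnegative functions $y_j$ of time, put
$$\Sigma_t(y_j)=\sum_{j,n\ge0}\ \sup_{I_{j,n}\cap[0,t)}y_j^\theta,\qquad\sup\emptyset=0.$$
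For a path $u$ and a distribution $v$, define
$$[u]_t=\Sigma_t\big(2^{rj}|u|_{(j)}\big),\qquad\zn v=\sum_j\big(2^{rj}|v|_{(j)}\big)^\theta,\qquad Z=\{v:\zn v<\infty\}=B^r_{q,\theta}.$$
Both expressions are subadditive, $\|v\|_\rho^\theta\le\|v\|_r^\theta\le\zn v$, and $E^\sigma\subset Z$ for $\sigma>r$.

\begin{defn}
A \emph{solution} of \eqref{sde} is a pair $(u,\tau)$, where $\tau$ is a stopping time and $u$ is adapted with paths in $C([0,\tau);E^\rho)$, such that every Fourier coefficient satisfies the integrated equation on $[0,\tau)$. The stochastic integrals are defined by stopping when $\|u\|_\rho$ reaches $n$, $n\to\infty$. It is an \emph{$(r,\theta)$-solution} if, in addition, $u(t)\in\calp_\theta$ and $[u]_t<\infty$ for all $t<\tau$.
\end{defn}

\begin{thm}\label{main1}
Assume {\bf (H1)}--{\bf (H3)}. Let $(r,\theta)$ be admissible and let $u_0$ be $\calf_0$-measurable with values in $Z\cap\calp_\theta$.

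{\rm(a)} There is an $(r,\theta)$-solution $(u,\tau)$ with $\tau>0$ almost surely, which extends every other $(r,\theta)$-solution with datum $u_0$.

{\rm(b)} Almost surely on $\{\tau<\infty\}$, $u(t)$ does not converge in $E^\rho$ to a point of $\calp_\theta$ as $t\uparrow\tau$.

{\rm(c)} Let $u_0^n$ be data of the same kind with $\zn{u^n_0-u_0}\to0$ in probability, and let $(u^n,\tau^n)$ be their maximal solutions. Set $D_n(t)=\sup_{s\le t}\zn{u^n(s)-u(s)}$ if $t<\tau\wedge\tau^n$, and $D_n(t)=\infty$ otherwise. Then $D_n(t)\to0$ in probability on $\{t<\tau\}$, for every $t$.
\end{thm}

For smooth nonlinearities the auxiliary exponent $\theta$ disappears from the statement.

\begin{thm}\label{main2}
Assume {\bf (H1)}, {\bf (H3)}, and {\bf (H2)} for every $M>\rho$. Let $\sigma>\rho$, $u_0\in E^\sigma$ and $\Lambda(u_0)<0$. Then \eqref{sde} has a solution $(u,\tau)$ with $\tau>0$ and $\Lambda(u(t))<0$ for $t<\tau$, such that
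\begin{equation}\label{class}
u\in C([0,\tau);E^r)\cap C((0,\tau);C^\infty)
\end{equation}
for every $r<\sigma$. Moreover:

{\rm(a)} If $(u',\tau')$ is a solution with datum $u_0$ that satisfies \eqref{class} on $[0,\tau')$ for some $r>\rho$, then $u'=u$ on $[0,\tau\wedge\tau')$.

{\rm(b)} Almost surely on $\{\tau<\infty\}$, either $\limsup_{t\uparrow\tau}\|u(t)\|_r=\infty$ for every $r>\rho$, or $u(t)$ converges in $E^\rho$ to a limit $u(\tau)$ with $\Lambda(u(\tau))\ge0$.

{\rm(c)} If $u_0^n\to u_0$ in $E^\sigma$, then $\p(\tau^n\le t<\tau)\to0$, and $u^n\to u$ in $C([0,t];E^r)$ in probability on $\{t<\tau\}$, for all $t>0$ and $r<\sigma$.
\end{thm}

The next theorem shows that the sign condition is the right one.

\begin{thm}\label{main3}
Assume {\bf (H1)}--{\bf (H3)}. Let $\rho<\sigma<M$, $u_*\in E^\sigma$ and $\Lambda(u_*)>0$. Then there are $r\in(\rho,\sigma)$ and data $u_0$, arbitrarily close to $u_*$ in $E^\sigma$, with the following property. On any stochastic basis, every solution of \eqref{sde} with paths in $C([0,\tau);E^r)$ has $\tau=0$ almost surely.
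\end{thm}

\subsection{Linear equations and uniform estimates}

From here until the end of Section 2.4, $(r,\theta)$ is admissible. All paths have continuous Fourier coefficients. We record four properties of $[\cdot]_t$.

(N1) The function $t\mapsto[u]_t$ is nondecreasing and left continuous. Hence it is still at most $K$ at the time $\inf\{t:[u]_t>K\}$. It is finite if $t<\infty$ and $u$ is bounded in some $E^\sigma$ with $\sigma>r+m/\theta$.

(N2) $[u(s+\cdot)]_{t-s}\le2[u]_t$ and $[u]_t\le[u]_s+2[u(s+\cdot)]_{t-s}$, since a translate of $I_{j,n}$ meets at most two intervals of level $j$.

(N3) If $[u]_t<\infty$, then $u$ is continuous in $Z$ on $[0,t)$. For $s<t$ we have $\zn{u(s)}\le[u]_t$ and $[u]_{s+}\le[u]_s+\zn{u(s)}$. Also
$$\int_0^t\sum_j\big(2^{(r+m/\theta)j}|u(s)|_{(j)}\big)^\theta ds\le[u]_t.$$

(N4) If $[u]_t<\infty$ and $\bar u$ is a trigonometric polynomial, then $[u(s+\cdot)-\bar u]_h\to\zn{u(s)-\bar u}$ as $h\downarrow0$, locally uniformly in $s\in[0,t)$. Indeed, the high levels contribute at most twice a tail of the series $[u]_t$, and each remaining level has a single interval when $h$ is small.

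\begin{lem}\label{mom}
The set $\cals_\theta$ is open, and $\E\|U(t)\|^\theta\le Ce^{-ct}$ with $c>0$, uniformly on each compact subset of $\cals_\theta$. The sets $\calp_\theta$ are open in $E^\rho$, they increase as $\theta$ decreases, and their union is $\{\Lambda<0\}$.
\end{lem}

\begin{proof}
By independence of increments, $t\mapsto\E\|U(t)\|^\theta$ is submultiplicative. It is locally bounded in $(t,a,b)$ and continuous in $(a,b)$. This gives the first assertion. The symbols of $u$ with $|\xi|=1$ form a compact set that depends continuously on $u$, so $\calp_\theta$ is open. Jensen's inequality gives the monotonicity in $\theta$ and shows that $\Lambda<0$ on $\calp_\theta$.

Conversely, if $\lambda(a,b)<0$, then $\E\log\|U(t)\|<0$ for some $t$. Since $\theta^{-1}(\E\|U(t)\|^\theta-1)$ decreases to this number as $\theta\downarrow0$, we get $(a,b)\in\cals_\theta$ for small $\theta$. By compactness, one $\theta$ serves for all symbols of $u$.
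\end{proof}

The next lemma is the discrete form of Duhamel's principle.

\begin{lem}\label{duh}
Let $\calk\subset\cals_\theta$ be compact and $(a,b)\in\calk$. Let $\tau$ be a stopping time, and let $y$ be a continuous adapted $L^q(\T^d;\mathbb C^N)$-valued solution on $[0,\tau)$ of
$$dy=(ay+f)\,dt+\sum_k(b_ky+g_k)\,dW_k,$$
with $f,g$ progressively measurable. Then, with $I_n=[n,n+1)\cap[0,\tau)$,
$$\E\sum_n\sup_{I_n}|y|_q^\theta\le C_\calk\,\E|y(0)|_q^\theta+C_\calk\,\E\sum_n\Big(\int_{I_n}(|f|_q^2+|g|_q^2)\,dt\Big)^{\theta/2}.$$
\end{lem}

\begin{proof}
We may assume that the right side is finite. Put $f=g=0$ after $\tau$ and extend $y$ by the equation. By Lemma \ref{mom} there is an integer $K$ with $\E\|U(K)\|^\theta\le\frac12$ on $\calk$. On $[nK,(n+1)K]$ write $y(t)=U(t,nK)y(nK)+z_n(t)$, where the propagator $U(t,nK)$ is independent of $\calf_{nK}$.

By \eqref{bdg} and Gronwall's inequality, $\E|z_n(\vartheta)|_q^2\le C\,\E\int_{nK}^\vartheta(|f|_q^2+|g|_q^2)\,dt$ for every stopping time $\vartheta$ with values in this interval. Lenglart's inequality (Proposition \ref{prob}) gives
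$$\E\sup|z_n|_q^\theta\le C\beta_n,\qquad\beta_n=\E\Big(\int_{nK}^{(n+1)K}(|f|_q^2+|g|_q^2)\,dt\Big)^{\theta/2}.$$
Hence $\alpha_n=\E|y(nK)|_q^\theta$ satisfies $\alpha_{n+1}\le\frac12\alpha_n+C\beta_n$, and the expected supremum of $|y|_q^\theta$ over the interval is at most $C(\alpha_n+\beta_n)$. Summation over $n$ completes the proof.
\end{proof}

For an integer $L\ge0$, set
$$P_jv=2^{(r-\rho)j}\|v-S_{j-L}v\|_\rho,\qquad Q_jv=2^{(r-M)j}\|S_{j-L}v\|_M,\qquad\nu=\theta(M-r)-m>0.$$

\begin{lem}\label{split}
$\Sigma_t(P_jv)\le C_L[v]_t$ and $\Sigma_t(Q_jv)\le C2^{-\nu L}[v]_t$, where $C$ does not depend on $L$.
\end{lem}

\begin{proof}
With $y_i=2^{ri}|v|_{(i)}$ we have
$$P_jv\le C\sum_{i\ge j-L}2^{(r-\rho)(j-i)}y_i,\qquad Q_jv\le C\sum_{i\le j-L+1}2^{(r-M)(j-i)}y_i.$$
An interval of level $i$ meets at most $2+2^{m(j-i)}$ intervals of level $j$. Take $\theta$-th powers term by term and sum over $n$ and $j$.
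\end{proof}

For a time horizon $T$ and $t\le T$, forcing terms are measured by
$$\fn\bff_t=\Sigma_t\big(\omega_j2^{rj}|\bff|_{(j)}\big),\qquad\omega_j=\min\{1,T/h_j\}^{1/2}.$$
Each $\omega_j$ tends to zero as $T\to0$.

\begin{lem}\label{lin}
Let $u_*\in\calp_\theta$. There are a constant $C_0$ and a neighbourhood $\mathcal U$ of $u_*$ in $E^\rho$ such that for every trigonometric polynomial $\bar u\in\mathcal U$ the following holds when $T\le T_0(\bar u)$. If $\tau\le T$ is a stopping time, $v(0)$ is $\calf_0$-measurable, $\bff$ is adapted and $\E(\zn{v(0)}+\fn\bff_\tau)<\infty$, then
$$dv=(\bL(\bar u)v+\bff)\,d\bW$$
has exactly one solution on $[0,\tau)$ with $\E[v]_\tau<\infty$, and
\begin{equation}\label{mr}
\E[v]_\tau\le C_0\,\E\big(\zn{v(0)}+\fn\bff_\tau\big).
\end{equation}
\end{lem}

\begin{proof}
Write $\bL=(A,B)$ and, for $0\le\mu\le1$, let
$$\bL_\mu=\big(\mu^2A-(1-\mu^2)(-\Delta)^{m/2},\ \mu B\big).$$
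This again has the form \eqref{L}. The solution of \eqref{U} for its symbol has the law of $e^{-(1-\mu^2)|\xi|^mt}U(\mu^2t)$. Hence the symbols of $\bL_\mu(u_*)$, for $x\in\T^d$, $\frac14\le|\xi|\le1$ and $0\le\mu\le1$, form a compact set $\calk\subset\cals_\theta$. We first prove \eqref{mr} for $\bL_\mu(\bar u)$, uniformly in $\mu$, assuming $\E[v]_\tau<\infty$.

Let $0<\eta<\frac1{16}$. Choose a finite smooth partition of unity $\{\zeta_\beta\}$ on $\{\frac14\le|\xi|\le1\}$, with $\zeta_\beta$ supported within distance $\eta$ of a point $\xi_\beta$ of this annulus. Choose a finite smooth partition of unity $\{\chi_\alpha\}$ on $\T^d$, points $x_\alpha$ and a bounded neighbourhood $\mathcal U$ so that, for $\bar u\in\mathcal U$, the coefficients of $\bL(\bar u)$ on $\operatorname{supp}\chi_\alpha$ differ by at most $\eta$ from those of $\bL(u_*)$ at $x_\alpha$. For the noise, the suprema of the differences are measured in $\ell^2$.

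Fix $j\ge1$, put $z=\zeta_\beta(2^{-j}D)\Delta_jv$ and $y=\chi_\alpha z$, and let $(a,b)\in\calk$ be the symbol at $(x_\alpha,\xi_\beta)$. We claim that
\begin{gather}
dy=2^{mj}(ay+e)\,dt+2^{mj/2}\sum_k(b_ky+e'_k)\,dW_k,\label{fr1}\\
|e|_q+|e'|_q\le C_1\eta|y|_q+C_\eta|\bff|_{(j)}+C_{\eta,\bar u}2^{-j}2^{-rj}(P_jv+Q_jv),\label{fr2}
\end{gather}
where $L=0$ and $C_1$ does not depend on $\eta$, $\bar u$ or $\mu$.

Consider a term $a_l\varphi_l(D)v$ of the drift. Apply \eqref{comm} to $\varphi_l(D)(v-S_jv)$ with index $\rho-m$, and to $\varphi_l(D)S_jv$ with index $M-m$. This shows that commuting $a_l$ with $\zeta_\beta(2^{-j}D)\Delta_j$ produces an error of the last type in \eqref{fr2}. What remains is
$$a_l\chi_\alpha\varphi_l(D)z=2^{mj}a_l\big(\varphi_l(\xi_\beta)y+\chi_\alpha\varrho(2^{-j}D)z\big),\qquad\varrho(\xi)=(\varphi_l(\xi)-\varphi_l(\xi_\beta))\,\chi\Big(\frac{\xi-\xi_\beta}{2\eta}\Big).$$
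By scaling, the kernel of $\varrho(2^{-j}D)$ has $L^1$ norm at most $C\eta$. Commuting it with $\chi_\alpha$ therefore gives $|\chi_\alpha\varrho(2^{-j}D)z|_q\le C\eta|y|_q+C_\eta2^{-j}|v|_{(j)}$, and $2^{rj}|v|_{(j)}\le P_jv+Q_jv$. Replacing $a_l$ by its frozen value costs $C\eta|y|_q$. The noise terms are treated in the same way and summed in $\ell^2$. This proves the claim. For $j=0$, \eqref{fr1}--\eqref{fr2} hold trivially with $y=\Delta_0v$ and any $(a,b)\in\calk$.

Apply Lemma \ref{duh} to $t\mapsto y(h_jt)$. Since $\tau\le T$,
$$\E\sum_n\sup|y|_q^\theta\le C_\calk\E|y(0)|_q^\theta+C_\calk\,\omega_j^\theta\,\E\sum_n\sup\,(|e|_q+|e'|_q)^\theta,$$
with suprema over $I_{j,n}\cap[0,\tau)$. Fix $\eta$ so that $C_\calk(C_1\eta)^\theta\le\frac12$ and absorb the first term of \eqref{fr2}. Multiply by $2^{\theta rj}$ and sum over $\alpha,\beta,j$. By Lemma \ref{split},
\begin{equation}\label{fr3}
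\E[v]_\tau\le\tfrac12C_0\,\E\big(\zn{v(0)}+\fn\bff_\tau\big)+C_{\bar u}\sup_j(2^{-j}\omega_j)^\theta\,\E[v]_\tau,
\end{equation}
with $C_0$ independent of $\bar u\in\mathcal U$ and $\mu$. The supremum tends to zero with $T$. This gives \eqref{mr} and uniqueness.

Adapted processes with $\E[v]_\tau<\infty$ form a complete space for the metric $\E[v-v']_\tau$. If $\mu=0$ and the data have finite spectrum, the equation is a finite linear system, and its solution lies in this space by Proposition \ref{prob}. General data are approximated by $S_iv(0)$ and $S_i\bff$, using \eqref{mr}. Since $\bL_\mu(\bar u)$ maps $E^\rho$ to $Y^\rho$ and $E^M$ to $Y^M$, Lemma \ref{split} gives
$$\fn{(\bL_\mu(\bar u)-\bL_{\mu'}(\bar u))v}_\tau\le C_{\bar u}|\mu-\mu'|^\theta[v]_\tau.$$
By \eqref{mr} and the contraction principle, solvability passes from $\mu$ to $\mu'$ whenever $C_0C_{\bar u}|\mu-\mu'|^\theta<1$. We reach $\mu=1$ in finitely many steps.
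\end{proof}

\subsection{Estimates of the nonlinear terms}

In the next lemma $\delta$ does not depend on $\bar u$. This is what allows rough initial data.

\begin{lem}\label{non}
Let $u_*\in\calp_\theta$, and let $C_0,\mathcal U$ be as in Lemma \ref{lin}. There is $\delta>0$ with the following property. Put $\calb=\{v:\|v\|_\rho^\theta\le\delta\}$, and let $\bar u$ be a trigonometric polynomial with $\|\bar u-u_*\|_\rho^\theta<\delta$. Then $\bar u\in\mathcal U$, $\bar u+\calb\subset\calp_\theta$, and for some $T\le T_0(\bar u)$ the map $\bR(v)=\bF(\bar u+v)-\bL(\bar u)v$ satisfies
\begin{equation}\label{nl}
C_0\fn{\bR(v)-\bR(v')}_t\le\frac18[v-v']_t+\frac{[v]_t+[v']_t}{16\delta}\,\sup_{[0,t)}\|v-v'\|_\rho^\theta
\end{equation}
for all $t\le T$ and all $\calb$-valued paths with $[v]_t+[v']_t<\infty$.
\end{lem}

\begin{proof}
The two inclusions hold for small $\delta\le1$. Let $w=v-v'$, $v_\mu=v'+\mu w$ and $S=S_{j-L}$. Then $\bR(v)-\bR(v')$ is the integral over $\mu\in[0,1]$ of
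\begin{align*}
&\big(D\bF(\bar u+v_\mu)-D\bF(\bar u)\big)(w-Sw)+\big(D\bF(\bar u)-\bL(\bar u)\big)(w-Sw)\\
&\quad+\big(D\bF(\bar u+v_\mu)-D\bF(\bar u+Sv_\mu)\big)Sw+\big(D\bF(\bar u+Sv_\mu)-\bL(\bar u)\big)Sw.
\end{align*}
Estimate the first and third terms in $Y^\rho$ by (H1), and the second in $Y^\rho$ by (H3), which extends to $w\in E^\rho$ by density. Estimate the fourth in $Y^M$ by (H2) and
$$\|\bL(\bar u)Sw\|_M\le C\|Sw\|_M+C_{\bar u}\|Sw\|_\rho.$$
For the last bound, commute the coefficients with $\Delta_i$ by \eqref{comm}. This gives $C\|Sw\|_M+C_{\bar u}\|Sw\|_{M-1/2}$, where $C$ involves only the sup norms of the coefficients, and interpolation finishes the estimate. Altogether,
\begin{align*}
2^{rj}|\bR(v)-\bR(v')|_{(j)}\le{}&C\big(\delta^{1/\theta}+2^{-\kappa(j-L)}\big)P_jw+CQ_jw+C_{\bar u}2^{(r-M)j}\|w\|_\rho\\
&+C(P_jv+P_jv'+Q_jv+Q_jv')\|w\|_\rho,
\end{align*}
where $C$ does not depend on $\bar u$, $\delta$ or $L$. By Lemma \ref{split},
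$$\fn{\bR(v)-\bR(v')}_t\le\big(C2^{-\nu L}+C_L\delta+\eps(T)\big)[w]_t+C_L([v]_t+[v']_t)\sup_{[0,t)}\|w\|_\rho^\theta,$$
where
$$\eps(T)=C_L\sup_j(\omega_j2^{-\kappa j})^\theta+C_{\bar u}\sum_j(1+T2^{mj})\,\omega_j^\theta\,2^{\theta(r-M)j}.$$
Since $\nu>0$, $\eps(T)\to0$ as $T\to0$. Choose first $L$, then $\delta$, and finally $T=T(\bar u)$.
\end{proof}

We call such a triple $(\bar u,\delta,T)$, together with its constant $C_0$, a \emph{chart}. Trigonometric polynomials are dense in the separable spaces $E^\rho$ and $Z$. We can therefore fix countably many charts such that
\begin{equation}\label{cover}
\text{the sets }\{\|\cdot-\bar u\|_\rho^\theta<\delta\}\text{ cover }\calp_\theta,\quad\text{and the sets }\{\zn{\cdot-\bar u}<\delta/4\}\text{ cover }Z\cap\calp_\theta.
\end{equation}
By (H2) and $\nu>0$, $\fn{\bR(0)}_T=\fn{\bF(\bar u)}_T<\infty$.

Let $\bar u+v$ and $\bar u+v'$ be solutions on $[0,\tau)$ with $\tau\le T$. By \eqref{mr} and \eqref{nl},
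\begin{equation}\label{stab}
\E[v-v']_\tau\le2C_0\E\zn{v(0)-v'(0)}\qquad\text{if }[v]_\tau,[v']_\tau\le\delta.
\end{equation}
Suppose only that $v$ takes values in $\calb$ and $[v]_t<\infty$ for $t<\tau$. Then
\begin{equation}\label{tame}
\E[v]_\tau\le2C_0\big(\E\zn{v(0)}+\fn{\bF(\bar u)}_T\big).
\end{equation}
To see this, stop when $[v]_t$ exceeds $n$, use \eqref{nl} with $v'=0$, whose right side is at most $\frac3{16}[v]_t$, and let $n\to\infty$.

The constants do not depend on the stochastic basis. We may thus use all these estimates after moving the time origin to a stopping time and conditioning on an event known at that time.

\subsection{Proof of Theorem \ref{main1}}

{\bf Step (i)}: Local existence. By \eqref{cover} and conditioning on $\calf_0$, we may assume that $\zn{u_0-\bar u}<\delta/4$ for one chart. Put $v_0=0$ and $\tau_0=T$. Given $v_{n-1}$ and $\tau_{n-1}$, let $v_n$ be the solution on $[0,\tau_{n-1})$, provided by Lemma \ref{lin}, of
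$$dv_n=\big(\bL(\bar u)v_n+\bR(v_{n-1})\big)d\bW,\qquad v_n(0)=u_0-\bar u.$$
Set $w_n=v_n-v_{n-1}$ and
$$\tau_n=\tau_{n-1}\wedge\inf\{t<\tau_{n-1}:[w_n]_t>2^{-n}\delta\}.$$
By (N1), $[v_n]_{\tau_n}\le\delta$, so \eqref{nl} allows the construction to continue. By (N4), $[w_1]_{0+}<\delta/4$ and $[w_n]_{0+}=0$ for $n\ge2$. Hence every $\tau_n$ is positive.

By \eqref{mr} and \eqref{nl}, $\E[w_{n+1}]_{\tau_n}\le\frac14\E[w_n]_{\tau_{n-1}}$, and therefore
$$\p(\tau_n<\tau_{n-1})\le2^n\delta^{-1}4^{1-n}\,\E[v_1]_T.$$
By the Borel--Cantelli lemma, $\tau_n$ is almost surely eventually constant. Its limit $\tau_\infty$ is thus positive. Since $[w_n]_{\tau_\infty}\le2^{-n}\delta$, the sequence $v_n$ converges in $Z$, uniformly on $[0,\tau_\infty)$, to some $v$ with $[v]_{\tau_\infty}\le\delta$. By (H1), $\bar u+v$ is an $(r,\theta)$-solution.

\medskip
{\bf Step (ii)}: Uniqueness. Let $(u,\tau)$ and $(u',\tau')$ be $(r,\theta)$-solutions with the same datum, and let $\vartheta=\inf\{t<\tau\wedge\tau':u(t)\ne u'(t)\}$. Suppose that $\vartheta<\tau\wedge\tau'$ with positive probability. On this event $u(\vartheta)=u'(\vartheta)$. Condition further on $\zn{u(\vartheta)-\bar u}<\delta/4$ for a suitable chart, and move the origin to $\vartheta$. By (N4), $[u-\bar u]_t$ and $[u'-\bar u]_t$ stay below $\delta$ up to a positive stopping time. By \eqref{stab}, $u=u'$ up to that time, a contradiction.

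Two $(r,\theta)$-solutions can therefore be joined into one with lifetime $\tau\vee\tau'$. The essential supremum of all lifetimes is then the limit of an increasing sequence of lifetimes. This proves (a).

\medskip
{\bf Step (iii)}: Continuation. Let $(u,\tau)$ be the maximal solution and let $\Omega_*$ be the event that $\tau<\infty$ and $u(t)$ converges in $E^\rho$ to some $u(\tau)\in\calp_\theta$. On $\Omega_*$, by \eqref{cover}, there are a chart, a rational $s$ and an integer $K$ such that
$$s<\tau<s+T,\qquad\zn{u(s)-\bar u}\le K,\qquad\|u-\bar u\|_\rho^\theta<\delta\ \text{ on }[s,\tau).$$
For each of these countably many choices, condition on $\{s<\tau,\ \zn{u(s)-\bar u}\le K\}$. Apply \eqref{tame} from time $s$ until the first of $\tau$, $s+T$ and the exit time from the ball. With (N2) we obtain $[u]_\tau<\infty$ almost surely on $\Omega_*$. In particular $u(\tau)\in Z\cap\calp_\theta$. Step (i), started at $\tau$, now extends the solution on $\Omega_*$. By maximality, $\p(\Omega_*)=0$. This proves (b).

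We note a fact that is used below. If $\tau<\infty$ and a solution is bounded in $E^\rho$ on $[0,\tau)$, then by the equation each Fourier coefficient has a limit as $t\uparrow\tau$. Hence, almost surely on $\{\tau<\infty\}$,
\begin{equation}\label{conv}
\limsup_{t\uparrow\tau}\|u(t)\|_\beta<\infty\ \text{ for some }\beta>\rho\quad\Longrightarrow\quad u(t)\text{ converges in }E^\rho.
\end{equation}

{\bf Step (iv)}: Continuous dependence. Suppose that $D_n(s)\to0$ in probability on an event $A\in\calf_s$. Take a chart and $0<h\le T$. We claim that $D_n(s+h)\to0$ in probability on
$$A'=A\cap\big\{s+h<\tau,\ [u(s+\cdot)-\bar u]_h<\delta/4\big\}.$$
Let $\sqrt\eps<\delta/4$. Condition on $A\cap\{D_n(s)\le\eps\}$ and move the origin to $s$. Let $\vartheta$ be the minimum of $h$, the two lifetimes, and the first time at which $[u-\bar u]_t$ or $[u^n-u]_t$ exceeds $\delta/2$. By \eqref{stab}, $[u^n-u]_\vartheta\le\sqrt\eps$ outside an event of probability at most $2C_0\sqrt\eps$.

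Consider the part of $A'$ outside that event. There $u^n$ does not end at $\vartheta$, by (b), \eqref{conv} and $\bar u+\calb\subset\calp_\theta$. By (N3), $[u^n-u]_{\vartheta+}\le2\sqrt\eps<\delta/2$. Hence $\vartheta=h$ and, in the original time, $D_n(s+h)\le\sqrt\eps$. The claim follows.

If $t<\tau$, then $u([0,t])$ is a compact subset of $Z\cap\calp_\theta$. By \eqref{cover} and (N4), for large $K$ each of the $K$ equal subintervals of $[0,t]$ satisfies the condition in $A'$ for some chart with $T\ge t/K$. So $\{t<\tau\}$ is a countable union of events on each of which finitely many applications of the claim give $D_n(t)\to0$. This proves (c). \qed

\subsection{Proof of Theorem \ref{main2}}

Every pair with $r>\rho$ and $0<\theta\le1$ is now admissible for some $M$. Fix $r\in(\rho,\sigma)$. By Lemma \ref{mom}, $u_0\in\calp_\theta$ for all small $\theta$. Let $(u_\theta,\tau_\theta)$ be the maximal $(r,\theta)$-solution.

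\medskip
{\bf Step (i)}: Smoothness. If $r'>r$, an $(r',\theta)$-solution is an $(r,\theta)$-solution. By Theorem \ref{main1}(b), for a datum in $B^{r'}_{q,\theta}$ the two maximal solutions have the same lifetime. In particular $\tau_\theta$ does not depend on $r$.

Take $r'=r+m/\theta$. By (N3) and Fubini's theorem, for almost every $s$ we have $u_\theta(s)\in B^{r'}_{q,\theta}$ almost surely on $\{s<\tau_\theta\}$. Restarting at such times shows that $u_\theta$ is an $(r',\theta)$-solution on $[s,\tau_\theta)$ for every $s>0$. Iteration gives \eqref{class} on $[0,\tau_\theta)$.

\medskip
{\bf Step (ii)}: The limit $\theta\to0$. Let $\theta'<\theta$. Since $\ell^{\theta'}\subset\ell^\theta$, $u_{\theta'}$ is an $(r,\theta)$-solution until it leaves the open set $\calp_\theta$. So $u_{\theta'}=u_\theta$ on $[0,\tau_\theta\wedge\tau_{\theta'})$, and Theorem \ref{main1}(b) gives $\tau_{\theta'}\ge\tau_\theta$. The solutions therefore combine to a solution $u$ with lifetime $\tau=\lim_{\theta\downarrow0}\tau_\theta$. Assertion (c) follows from Theorem \ref{main1}(c).

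If the alternative in (b) fails, then by \eqref{conv} the path extends continuously in $E^\rho$ to $[0,\tau]$, with values in $\{\Lambda<0\}$. By compactness its range lies in one $\calp_\theta$. This contradicts Theorem \ref{main1}(b) at the time $\tau_\theta\le\tau$.

\medskip
{\bf Step (iii)}: Uniqueness. Let $(u',\tau')$ satisfy \eqref{class} with an exponent $r'>\rho$, and take $\rho<r<\min\{r',\sigma\}$. Choose a chart with $\|u_0-\bar u\|_\rho^\theta<\delta$. Let $\vartheta$ be the minimum of $\tau'$, $T$, and the first time at which $\|u'-\bar u\|_\rho^\theta\ge\delta$ or $\|u'\|_{r'}\ge\|u_0\|_{r'}+1$. Then $\vartheta>0$ wherever $\tau'>0$.

By (N1) and smoothness, \eqref{tame} applies on $[\eps,\vartheta)$, and the bound is independent of $\eps>0$. By (N2) and monotone convergence, $[u']_\vartheta<\infty$. Hence $u'$ is an $(r,\theta)$-solution until it leaves $\calp_\theta$, and $u'=u$ on $[0,\tau'\wedge\tau_\theta)$. Letting $\theta\to0$ proves (a). \qed

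\subsection{Proof of Theorem \ref{main3}}

Choose $x_0$ and a unit vector $\xi_0$ such that the symbol $(a,b)$ at $(u_*,x_0,\xi_0)$ has $\lambda=\lambda(a,b)>0$. Let $\zeta\not\equiv0$ be real, smooth and supported in the unit ball. For large $j$ put
$$\Phi_j(x)=\sum_{n\in\mathbb Z^d}\zeta\big(2^{-j/2}(n-2^j\xi_0)\big)e^{in\cdot(x-x_0)},\qquad\ell_ju=2^{-jd/(2q)}\int_{\T^d}u\,\overline{\Phi_j}\,dx\in\mathbb C^N.$$
For pairs, put $\ell_j(f,g)=(2^{-mj}\ell_jf,\,2^{-mj/2}(\ell_jg_k)_k)$. By Poisson summation, for every $K$,
\begin{equation}\label{pack}
|\Phi_j(x)|\le C_K2^{jd/2}\big(1+2^{j/2}\operatorname{dist}(x,x_0)\big)^{-K},
\end{equation}
uniformly for $\zeta$ in bounded sets of test functions. By H\"older's inequality and the location of the spectrum, $|\ell_j\,\cdot|\le C_\beta2^{-\beta j}\|\cdot\|_\beta$ for every real $\beta$. Set
$$r_1=\frac{\rho+\sigma}2,\qquad\delta_0=\frac m5\cdot\frac{r_1-\rho}{r_1-\rho+m}.$$

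{\bf Step (i)}: Reduction to the symbol. We show that there is $\gamma>0$, depending only on $\rho,\sigma,M,m,\kappa$, with the following property. Let $r\in[r_1,\sigma)$ and let $u_0\in E^\sigma$ satisfy $Ju_0(x_0)=Ju_*(x_0)$. If $\|u\|_r\le R$ and $\|u-u_0\|_\rho\le2^{-\delta_0j}$, then for large $j$
\begin{equation}\label{red}
\big|\ell_j\bF(u)-\big(a\ell_ju,(b_k\ell_ju)_k\big)\big|\le C2^{-(r+\gamma)j}.
\end{equation}

Let $L=\lfloor\eps j\rfloor$ with $0<\eps<\frac12$, $v=S_{j-L}u$ and $w=S_{j+L}u-v$. Then $\ell_jw=\ell_ju$ for large $j$, and $\|w\|_\beta\le C2^{(\beta-r)j+|\beta-r|L}$ for every $\beta$. Write
\begin{align*}
\bF(u)={}&\big(\bF(u)-\bF(v+w)\big)+\bF(v)+\big(\bF(v+w)-\bF(v)-D\bF(v)w\big)\\
&+\big(D\bF(v)-\bL(v)\big)w+\bL(v)w.
\end{align*}
Below, $K$ depends only on $\rho,\sigma,m$. By (H1), (H2), (H1) and (H3) respectively, $2^{rj}\ell_j$ of the first four terms is bounded by a constant times
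$$2^{-(r-\rho)L},\qquad2^{-(M-r)L},\qquad2^{-(r-\rho)j+KL},\qquad2^{-\kappa j+KL}.$$

The coefficients of $\bL(v)$ at $x$ differ from those of $\bL(u_*)$ at $x_0$ by at most
$$C\big(\operatorname{dist}(x,x_0)^\kappa+2^{-\delta_0j}+2^{-(r-\rho)j/2}\big).$$
Moreover, $|w|_q$, $2^{-mj}|\varphi_l(D)w|_q$ and $2^{-mj/2}|\psi_l(D)w|_q$ are at most $C2^{-rj+KL}$. By \eqref{pack}, freezing the coefficients changes $2^{rj}\ell_j\bL(v)w$ by at most
$$C2^{KL}\big(2^{-\kappa j/2}+2^{-\delta_0j}+2^{-(r-\rho)j/2}\big).$$
Finally, the test functions $2^{j/2}(\varphi_l(\xi_0+2^{-j/2}\,\cdot)-\varphi_l(\xi_0))\zeta$ form a bounded set, and likewise for $\psi_l$. So freezing the frequency at $2^j\xi_0$ costs $C2^{KL-j/2}$. A small choice of $\eps$ gives \eqref{red}.

\medskip
{\bf Step (ii)}: Choice of the data. By Gronwall's inequality there is $C_*>0$ such that the $\mathbb C^N$-valued solution of
$$dz=(az+f)\,dt+\sum_k(b_kz+g_k)\,dW_k,\qquad z(0)=0,\qquad|f|+|g|\le1,$$
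satisfies $\E|z(t)|^2\le C_*e^{C_*t}$. Put $c=\gamma C_*^{-1}\log2$. By the Furstenberg--Kesten theorem \cite{fur}, $(cj)^{-1}\log\|U(cj)\|\to\lambda$ almost surely. Hence some vector $\mathbf e$ of the standard basis of $\R^N$ satisfies
\begin{equation}\label{grow}
\limsup_{j\to\infty}\p\big(|U(cj)\mathbf e|\ge e^{\lambda cj/2}\big)>0.
\end{equation}
Fix $r\in[r_1,\sigma)$ with $2^{\sigma-r}<e^{\lambda c/2}$. With $q'$ conjugate to $q$ and $j_0$ large, let
$$\Psi=\sum_{j\ge j_0}j^{-1}2^{-\sigma j}2^{-jd/(2q')}(\operatorname{Re}\Phi_j)\,\mathbf e.$$
By \eqref{pack}, $\Psi\in E^\sigma$. The spectra of the $\Phi_j$ and their conjugates are disjoint, so Parseval's identity gives $\ell_j\Psi=c_jj^{-1}2^{-\sigma j}\mathbf e$, where $c_j$ has a positive limit.

The map $u\mapsto Ju(x_0)$ is linear, continuous and of finite rank. Hence there are trigonometric polynomials $P$, arbitrarily close to $u_*-\Psi$ in $E^\sigma$, with $JP(x_0)=J(u_*-\Psi)(x_0)$. Take $u_0=\Psi+P$. Then $\ell_ju_0=\ell_j\Psi$ for large $j$.

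\medskip
{\bf Step (iii)}: Nonexistence. Let $(u,\tau)$ be a solution with paths in $C([0,\tau);E^r)$, and let $A=\{\tau>0\}\in\calf_0$. Put
$$\vartheta=\tau\wedge\inf\{t:\|u(t)\|_r>\|u_0\|_r+1\},\qquad\vartheta_j=\vartheta\wedge\inf\{t:\|u(t)-u_0\|_\rho>2^{-\delta_0j}\},\qquad t_j=cjh_j.$$
By (H1) and \eqref{bdg}, $\E\sup_{t<2t_j\wedge\vartheta}\|u(t)-u_0\|_{\rho-m}^2\le Ct_j$. So with probability tending to one, $\|u(t)-u_0\|_{\rho-m}\le2^{-mj/4}$ on this interval. Interpolation with the bound in $E^{r_1}$ gives $\p(A\cap\{\vartheta_j\le t_j\})\to0$.

Let $y(t)=\ell_ju(h_jt)$, and let $U_j$ solve \eqref{U} with the Brownian motions $h_j^{-1/2}W_k(h_jt)$. By \eqref{red}, $y(t)=U_j(t)y(0)+z(t)$ for $h_jt<\vartheta_j$, where $z$ solves an equation as in Step (ii) with forcing cut off at $\vartheta_j/h_j$ and bounded by $C2^{-(r+\gamma)j}$. By the choice of $c$, $\E|z(cj)|^2\le C4^{-rj}$. Also $|y(cj)|\le C2^{-rj}$ on $\{t_j<\vartheta_j\}$. Hence the sequence
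$$1_A\,j^{-1}2^{(r-\sigma)j}\,|U_j(cj)\mathbf e|$$
is bounded in probability. But $U_j$ is independent of $A$ and has the law of $U$. By \eqref{grow} and the choice of $r$, this forces $\p(A)=0$. \qed

\section{Well-posedness of nonlinear systems and fractional $p$-Laplace equations}

Throughout this section $f$ and $g_k$ are smooth, and
$$\sum_k\|g_k\|_{C^i(K)}^2<\infty\quad\text{for all $i$ and all compact sets $K$.}$$
For finitely many Brownian motions this is no restriction.

\subsection{Fully nonlinear systems of arbitrary order}

Let $Ju=(u,\varphi_1(D)u,\dots,\varphi_n(D)u)$. Each $\varphi_i$ is smooth away from $0$, is positively homogeneous of degree $m_i\in(0,m]$, and preserves real functions. Put $\varphi_0=1$ and $m_0=0$. Consider
\begin{equation}\label{gen}
du=f(x,Ju)\,dt+\sum_kg_k(x,Ju)\,dW_k,
\end{equation}
where $g_k(x,z_0,\dots,z_n)$ depends only on those $z_i$ with $m_i\le m/2$. This includes \eqref{sys}. The symbol is
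\begin{equation}\label{symb}
a=\sum_{m_i=m}\partial_{z_i}f(x,Ju(x))\,\varphi_i(\xi),\qquad b_k=\sum_{m_i=m/2}\partial_{z_i}g_k(x,Ju(x))\,\varphi_i(\xi).
\end{equation}

\begin{thm}\label{full}
Let $m+\frac dq<\rho<\sigma$ and $u_0\in E^\sigma$. If $\Lambda(u_0)<0$, then \eqref{gen} has a unique maximal solution with all the properties stated in Theorem \ref{main2}. If $\Lambda(u_0)>0$, then for some $r\in(\rho,\sigma)$, $u_0$ is a limit in $E^\sigma$ of data for which every solution that is continuous in $E^r$ has lifetime zero almost surely.
\end{thm}

\begin{proof}
We check (H1)--(H3) for every $M>\rho$. The arguments of $f$ lie in $E^{\rho-m}$ and those of $g_k$ in $E^{\rho-m/2}$. Both spaces are algebras embedded in $C^\kappa$ for small $\kappa$. Taylor's formula and \eqref{prod}--\eqref{comp} give (H1).

The derivative of the drift is $\sum_i\partial_{z_i}f(x,Ju)\varphi_i(D)w$. By \eqref{prod}--\eqref{comp}, its norm in $E^{M-m}$ is at most $C_R(\|w\|_M+(1+\|u\|_M)\|w\|_\rho)$. A term with $m_i<m$ has norm at most $C_R\|w\|_{\rho-(m-m_i)}$ in $E^{\rho-m}$. The same bounds hold for the noise with $m/2$ in place of $m$, and they are square summable in $k$. This gives (H2), and (H3) with the symbol \eqref{symb} and small $\kappa$. Now apply Theorems \ref{main2} and \ref{main3}.
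\end{proof}

Since $C^\alpha\subset E^\sigma$ for $\sigma<\alpha$, a large $q$ covers every datum in $C^\alpha$ with $\alpha>m$.

\begin{example}
Condition \eqref{coer} with $c>0$ gives $\E\|U(t)\|^2\le Ne^{-ct}$, and hence $\Lambda<0$. For $N=1$,
$$\lambda=\operatorname{Re}a-\tfrac12\sum_k\operatorname{Re}(b_k^2).$$
For a scalar equation \eqref{sys} the $b_k$ are imaginary, so the two conditions agree. For systems they differ. Take $d=1$, $N=2$, and a nonlinear system whose linearization at $u_0$ has the principal part
$$dw=\alpha w_{xx}\,dt+\gamma\begin{pmatrix}0&-1\\1&0\end{pmatrix}w_x\,dW,\qquad\gamma\ne0.$$
For $|\xi|=1$ we have $\|U(t)\|=\exp(-(\alpha+\gamma^2/2)t+|\gamma W(t)|)$. Thus \eqref{coer} requires $\alpha>\gamma^2/2$, whereas the threshold in Theorem \ref{full} is $\alpha=-\gamma^2/2$. The moment of order $\theta$ decays only if $\theta<1+2\alpha/\gamma^2$, so arbitrarily small $\theta$ do occur.
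\end{example}

\subsection{Fractional $p$-Laplace equations with superlinear transport noise}

Let $N=1$ and $m=2s$. Put $\Gamma(z)=|z|^{p-2}z$ and $D_hu=|h|^{-s}(u(\cdot+h)-u)$. On periodic functions, symmetrizing the usual principal value integral gives
\begin{equation}\label{plap}
(-\Delta)^s_pu=c_{d,p,s}\int_{\R^d}D_{-h}\Gamma(D_hu)\,\frac{dh}{|h|^d},\qquad c_{d,p,s}>0.
\end{equation}

\begin{thm}\label{pla}
Let $0<s<1$. Suppose that $p=2$, or that $p\ge4$ and $\sum_k|\partial_zg_k(x,y,z)|^2>0$ for all $(x,y,z)$. Let
\begin{equation}\label{par}
q>d,\qquad s+\frac dq<r<2-s,\qquad\frac{2s}{2+s-r}<\theta<1.
\end{equation}
Then for every $u_0\in B^r_{q,\theta}$, equation \eqref{lap} has a unique maximal $(r,\theta)$-solution $(u,\tau)$. It has $\tau>0$ and depends continuously on $u_0$ as in Theorem \ref{main1}{\rm(c)}. Almost surely on $\{\tau<\infty\}$,
$$\limsup_{t\uparrow\tau}\|u(t)\|_\beta=\infty\qquad\text{for every }\beta>s+d/q.$$
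If $p$ is an even integer, then $u\in C((0,\tau);C^\infty)$.
\end{thm}

Every $u_0\in C^\alpha$ with $\alpha>s$ is covered by some choice of \eqref{par}. The noise $g_1=\gamma z(1+z^2)^\ell$, where $z=(-\Delta)^{s/2}u$, is allowed for all $\gamma\ne0$ and $\ell\ge0$.

\begin{proof}
Take any $\rho$ with $s+d/q<\rho<\min\{r,1+s\}$, and $M$ with $r+2s/\theta<M<2+s$. Let $Ju=(u,(-\Delta)^{s/2}u)$. Its components lie in the algebra $E^{\rho-s}$. The terms $f$ and $g_k$ are thus handled as in Theorem \ref{full}, and $f$ is of lower order. For $p=2$ the remaining term is a linear multiplier of degree $2s$.

Let $p\ge4$. We show that \eqref{plap} satisfies (H1)--(H3) with principal part zero. Choose $0<\eps<\min\{s,1-s\}$ with $\rho-2\eps>s+d/q$, and put $\varpi=\min\{|h|^\eps,|h|^{-s}\}$. We have $|\Delta_jD_hw|_q\le C|h|^{-s}\min\{1,2^j|h|\}|\Delta_jw|_q$ and $E^{\rho-\eps}\subset C^{s+\eps}$. Hence, for every $\sigma$,
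\begin{equation}\label{Dh}
\|D_hw\|_{\sigma-s}\le C\|w\|_\sigma,\qquad\|D_hw\|_{\rho-s}\le C|h|^{-\eps}\|w\|_{\rho-\eps},\qquad|D_hw|_\infty\le C\varpi\|w\|_{\rho-\eps}.
\end{equation}
Since $\Gamma\in C^3$, \eqref{c2} gives $\|\Gamma^{(i)}(v)\|_\sigma\le C|v|_\infty^{p-2-i}\|v\|_\sigma$ for $i=0,1$ and $0<\sigma<2$, and for $i=2$ and $0<\sigma<1$. Let $\|u\|_\rho,\|u'\|_\rho\le R$. Using \eqref{prod}, \eqref{Dh} and $\varpi^{p-2}\le\varpi^2$, we obtain for $0<\sigma<2$
\begin{align}
\|\Gamma(D_hu)\|_{\rho-s}&\le C_R\varpi^2,\nonumber\\
\|\Gamma'(D_hu)D_hw\|_\sigma&\le C_R\varpi^2\big(\|D_hw\|_\sigma+\|D_hu\|_\sigma\|w\|_{\rho-\eps}\big),\label{G1}\\
\|(\Gamma'(D_hu)-\Gamma'(D_hu'))D_hw\|_{\rho-s}&\le C_R\varpi^2\|u-u'\|_\rho\|w\|_\rho.\label{G2}
\end{align}
For \eqref{G2}, write the difference as an integral of $\Gamma''$. The integrand is a product of three factors, each bounded in $E^{\rho-s}$ and of size $O(\varpi)$ in $L^\infty$.

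The outer operator $D_{-h}$ costs $s$ derivatives uniformly in $h$, and $\int_{\R^d}\varpi^2(1+|h|^{-\eps})|h|^{-d}dh<\infty$. So these bounds give (H1). Estimate \eqref{G1} with $\sigma=M-s$ gives (H2). With $\sigma=\rho-s$ and the second bound in \eqref{Dh}, it gives (H3) for $\kappa\le\eps$.

The symbol is therefore real, with $b_k=\partial_zg_k\,|\xi|^s$, and with $a<0$ if $p=2$ and $a=0$ if $p\ge4$. Since $\theta<1$,
$$\E|U(t)|^\theta=\exp\Big(\theta t\Big(a-\frac{1-\theta}2\sum_kb_k^2\Big)\Big)<1.$$
Thus $\calp_\theta=E^\rho$ and Theorem \ref{main1} applies. The solution does not depend on $\rho$, so the blow-up statement follows from \eqref{conv} by taking $\rho<\beta$.

If $p$ is even, $\Gamma$ is a polynomial and \eqref{G1} holds for all $\sigma>0$ by \eqref{prod}. Then (H2) holds for every $M$, and Step (i) in the proof of Theorem \ref{main2} gives smoothness.
\end{proof}

\subsection{Global solutions for strong noise}

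Finally, consider
\begin{equation}\label{big}
du+(-\Delta)^s_pu\,dt=f(u)\,dt+\gamma(-\Delta)^{s/2}u\,dW,
\end{equation}
where $f$ is smooth and $yf(y)\le0$ for $|y|\ge K$.

\begin{thm}\label{glob}
Let $p=2$ or $p\ge4$, assume \eqref{par}, and let $u_0\in B^r_{q,\theta}$. Then the maximal solution of \eqref{big} satisfies $\p(\tau=\infty)\to1$ as $|\gamma|\to\infty$.
\end{thm}

\begin{proof}
Let $F(u)=f(u)-(-\Delta)^s_pu$. After rescaling time, the equation reads
$$du=\gamma^{-2}F(u)\,dt+(-\Delta)^{s/2}u\,dW.$$
Write $u=c+v$ with $c=\Delta_0u$. Let $R>\|u_0\|_r$ and $\vartheta=\tau\wedge\inf\{t:\|v(t)\|_r\ge R\}$. The mean satisfies $c'=\gamma^{-2}\Delta_0f(c+v)$, so $|c|\le|c(0)|+K+CR$ on $[0,\vartheta)$.

Since $F(c)$ is constant in $x$, for $j\ge1$ we have
$$\Delta_jF(u)=\Delta_j\big(F(c+v)-F(c+S_jv)\big)+\Delta_j\big(F(c+S_jv)-F(c)\big).$$
By (H1) and (H2), $2^{(r-2s)j}|\Delta_jF(u)|_q\le C_R(P_jv+Q_jv)$ on $[0,\vartheta)$, with $L=0$.

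Now repeat the proof of \eqref{fr3} for the operator $(0,(-\Delta)^{s/2})$, whose symbols lie in $\cals_\theta$. Its coefficients are constant, so we may take $\chi_\alpha\equiv1$ and no commutators occur. The block $j=0$ is absent because $\Delta_0v=0$. Hence the last term of \eqref{fr3} vanishes, and the estimate holds on every time interval with $\omega_j$ replaced by $1$. With $\vartheta_n=\vartheta\wedge n\wedge\inf\{t:[v]_t>n\}$, Lemma \ref{split} gives
$$\E[v]_{\vartheta_n}\le C_0\zn{u_0}+C_R|\gamma|^{-2\theta}\,\E[v]_{\vartheta_n},$$
where $C_0$ does not depend on $R$ or $\gamma$. For large $|\gamma|$ it follows that $\E[v]_\vartheta\le2C_0\zn{u_0}$.

If $\vartheta<\infty$, then $\vartheta<\tau$ by Theorem \ref{pla}, and so $[v]_\vartheta\ge R^\theta$. Therefore
$$\limsup_{|\gamma|\to\infty}\p(\tau<\infty)\le2C_0\zn{u_0}R^{-\theta}.$$
Since $R$ can be arbitrarily large, the proof is complete.
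\end{proof}

\section{Appendix}

We use the following standard facts on Besov spaces; see \cite[Chapter 2]{bcd}, whose proofs carry over to the torus. We have $E^\sigma\subset C^\beta$ for $0<\beta<\sigma-d/q$. A multiplier that is smooth away from $0$ and homogeneous of degree $\alpha>0$ maps $E^\sigma$ to $E^{\sigma-\alpha}$. For $\sigma>0$, smooth $H$ and $|v|_\infty\le R$,
\begin{gather}
\|vw\|_\sigma\le C(|v|_\infty\|w\|_\sigma+\|v\|_\sigma|w|_\infty),\label{prod}\\
\|H(\cdot,v)\|_\sigma\le C_R\|H\|_{C^i(K)}(1+\|v\|_\sigma),\label{comp}
\end{gather}
where $i$ and the compact set $K$ depend only on $\sigma$, $R$ and the dimensions.

\begin{prop}
{\rm(a)} Let $a\in C^\infty(\T^d)$, $\varrho\in C_c^\infty(\R^d\setminus\{0\})$ and $\sigma\in\R$. Then for some $i$ and all $j\ge0$,
\begin{equation}\label{comm}
\big|[\varrho(2^{-j}D),a]w\big|_q\le C\|a\|_{C^i}2^{-(1+\sigma)j}\|w\|_\sigma.
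\end{equation}
The same bound holds for $[\Delta_j,a]$.

{\rm(b)} Let $H\in C^2(\R)$, $H(0)=0$ and $0<\sigma<2$. With suprema taken over $[-|v|_\infty,|v|_\infty]$,
\begin{equation}\label{c2}
\|H(v)\|_\sigma\le C\big(\sup|H'|+|v|_\infty\sup|H''|\big)\|v\|_\sigma.
\end{equation}
If $\sigma<1$, then $H\in C^1$ suffices and the second term may be omitted.
\end{prop}

\begin{proof}
(a) Decompose $w=\sum_n\Delta_nw$, and fix $C_\varrho$ large in terms of the support of $\varrho$. If $|n-j|\le C_\varrho$, the first moment of the kernel gives the bound $C2^{-j}|\nabla a|_\infty|\Delta_nw|_q$. Otherwise $\varrho(2^{-j}D)\Delta_nw=0$, and only frequencies of $a$ of size at least $c2^{\max\{j,n\}}$ contribute. This gives the bound $C\|a\|_{C^i}2^{-i\max\{j,n\}}|\Delta_nw|_q$. Sum over $n$ with $i$ large. For $[\Delta_0,a]$ the bound is immediate.

(b) Let $\delta_hv=v(\cdot+h)-v$. The norm of $E^\sigma$ is equivalent to $|v|_q+(\int_{|h|<1}|h|^{-2\sigma-d}|\delta_h^2v|_q^2\,dh)^{1/2}$. Pointwise,
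$$|\delta_h^2H(v)|\le\sup|H'|\,|\delta_h^2v|+\sup|H''|\big(|\delta_hv|^2+|\delta_hv(\cdot+h)|^2\big).$$
The last term contributes $C\sup|H''|\,\|v\|^2_{B^{\sigma/2}_{2q,4}}$. Since $|\Delta_jv|_{2q}^2\le C|v|_\infty|\Delta_jv|_q$, this is at most $C\sup|H''|\,|v|_\infty\|v\|_\sigma$. For $\sigma<1$, use first differences.
\end{proof}

Part (a) below expresses the martingale type 2 of $L^q$ \cite{brz}. Part (b) is Lenglart's inequality \cite[Proposition IV.4.7]{rev}.

\begin{prop}\label{prob}
{\rm(a)} For $2\le q<\infty$ and progressively measurable $g$,
\begin{equation}\label{bdg}
\E\sup_{t\le T}\Big|\sum_k\int_0^tg_k\,dW_k\Big|_q^2\le C_q\,\E\int_0^T|g|_q^2\,dt.
\end{equation}

{\rm(b)} Let $X\ge0$ and $A$ be continuous adapted processes starting at zero, with $A$ nondecreasing. If $\E X_\vartheta\le\E A_\vartheta$ for all bounded stopping times $\vartheta$, then $\E\sup_tX_t^k\le\frac{2-k}{1-k}\,\E A_\infty^k$ for $0<k<1$.
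\end{prop}

\end{document}
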